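\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\Top}{\mathcal{T}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf The topological invariance of the Bergman fan}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
Given an essential hyperplane arrangement in $\C P^d$ with connected matroid, we prove that the homeomorphism type of the complement, and even its proper homotopy type, determines the Bergman fan of the matroid. If the matroid stays connected when a point or a line is contracted, then the matroid itself is determined. This extends the theorem of Jiang and Yau on line arrangements to all dimensions. For real arrangements with connected matroid, we obtain a complete combinatorial classification of the complements up to homeomorphisms that commute with complex conjugation. When the matroid is disconnected, we show that homotopy equivalent complements are always diffeomorphic.
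\end{quote}
}
\bigskip

\section{Introduction}

Let $\A=\{H_i\mid i\in E\}$ be a finite set of hyperplanes in $\C P^d$, $d\geq1$, with $H_i$ cut out by a linear form $z_i$, and let $U=U(\A)$ be its complement. All of our arrangements are {\em essential}, meaning that the hyperplanes have no common point.\footnote{Affine arrangements are included by adjoining the hyperplane at infinity.} The linear dependencies among the $z_i$ define a simple matroid $M$ of rank $d+1$ on $E$, which carries the same information as the intersection lattice. For a second arrangement $\A'$ we write $U'$, $M'$, $E'$, and so on.

The matroid determines the cohomology ring of $U$ \cite{OT}, but not its fundamental group \cite{Ry}. We are concerned with the opposite direction: how much of $M$ can be read off from the space $U$? Falk \cite{Fa} showed that the homotopy type does not determine $M$. For lines, the homeomorphism type does.

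\begin{theorem}\label{jy}{\em\cite{JY}}
Two line arrangements in $\C P^2$ with homeomorphic complements have isomorphic matroids.
\end{theorem}

The proof applies Waldhausen's classification of graph manifolds to the boundary of $U$, and to our knowledge no counterpart has been found for $d\geq3$. The statement itself has to change, because in higher dimensions nonisomorphic matroids can have complements that are isomorphic as varieties \cite{EF,SW}. Such algebraic isomorphisms do preserve the following object \cite{KW}.

\begin{definition}
Let $N=\Z^E/\Z(1,\ldots,1)$, and for $F\subseteq E$ let $e_F=\sum_{i\in F}e_i\in N$. The {\em Bergman fan} $\Sigma=\Sigma(M)$ is the set of $x\in N_\R$ such that $\{i\mid x_i\geq t\}$ is a flat of $M$ for all $t\in\R$. An {\em isomorphism} of Bergman fans is a lattice isomorphism $N\to N'$ that carries $\Sigma$ onto $\Sigma'$.
\end{definition}

The forms $z_i$ embed $U$ in the torus $T=(\C^*)^E/\C^*$, and this identifies $H_1(U;\Z)$ with $N$. Our main result, Theorem \ref{main}, is that {\em if $M$ is connected and $U$ is homeomorphic to $U'$, then $\Sigma$ is isomorphic to $\Sigma'$.} A proper homotopy equivalence is enough, and the isomorphism is the induced map on $H_1$, corrected by signs. This is sharp: a simple matroid belongs to some arrangement with complement homeomorphic to $U$ if and only if its Bergman fan is isomorphic to $\Sigma$ (Corollary \ref{sharp}). We deduce that the matroid itself is a topological invariant whenever its contractions by flats of rank at most two are connected (Corollary \ref{matroid}).

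Now suppose that the $z_i$ have real coefficients, so that $\Z_2$ acts on $U$ by complex conjugation. Proudfoot \cite{Pr} computed the equivariant cohomology ring from the oriented matroid, and conjectured that in the connected case the oriented matroid can be recovered from the equivariant topology. His conjecture is modeled on one for complex arrangements, which he attributes to Eschenbrenner and Falk \cite{EF}. Both are stated in \cite{Pr} for the homotopy types of central complements, and both fail in that form (Example \ref{twist}). In Section \ref{real} we solve the problem for homeomorphisms: {\em if $M$ is connected, the Bergman fan together with the sign vectors of the chambers is a complete invariant of the equivariant homeomorphism type of $U$.} Under the hypothesis of Corollary \ref{matroid}, this invariant is the oriented matroid, up to a Cremona transformation.

The connectedness of $M$ cannot be dropped. In Section \ref{disc} we show that {\em if $M$ is disconnected, then $U$ and $U'$ are diffeomorphic as soon as they are homotopy equivalent.} This applies to the complement of every essential central arrangement in $\C^d$, and it is the reason that we work in projective space.

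Our main tool is the intersection pairing on twisted cohomology, introduced by Cho and Matsumoto \cite{CM,Ma}. Lam \cite{La} showed that on logarithmic forms this pairing is a Laplace transform of the Bergman fan. Logarithmic forms have no topological meaning, but in Section \ref{pairing} we obtain the same expression from a construction that uses only the proper homotopy type. Inverting the Laplace transform recovers each cone up to changing the signs of its rays, and in Section \ref{signs} we show that these sign changes come from a single linear map.

\section{Bergman fans}\label{fans}

We begin by recalling the structure of $\Sigma(M)$ for a loopless matroid $M$ of rank $d+1$; see \cite{AK,FS} and \cite[\S2]{SW}. If $x\in\Sigma$ has superlevel sets $\emptyset=F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_k=E$, put
$$M_x=\bigoplus_{t=1}^k\,(M|F_t)/F_{t-1}.$$
Its bases are the bases of $M$ of maximal $x$-weight. We write $\spn\tau$ for the linear span of a cone $\tau$, and $\Sigma/\tau\subseteq N_\R/\spn\tau$ for its star.

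\begin{theorem}\label{coarse}{\em\cite{AK,FS}}
The subsets of $\Sigma$ on which $M_x$ is constant are the relative interiors of the cones of a fan, the coarsest one with support $\Sigma$. It is refined by the unimodular fan whose maximal cones are spanned by $e_{F_1},\ldots,e_{F_d}$, for the complete flags of nonempty proper flats.

If $x$ is in the relative interior of a cone $\tau$, then $\spn\tau$ is spanned by the vectors $e_C$, where $C$ runs over the connected components of $M_x$. The star
$$\Sigma/\tau\subseteq N_\R/\spn\tau=\bigoplus_C\R^C/\R(1,\ldots,1)$$
is the product of the Bergman fans of these components. Every star is pure and connected in codimension one.
\end{theorem}

The word {\em cone} refers to the coarse structure unless we say otherwise. A {\em wall} is a cone of dimension $d-1$, and a {\em ray generator} is the primitive lattice vector on a ray. A {\em line} of a matroid is a flat of rank two, and it is {\em long} if it has at least three points. Passing from a matroid to its simplification does not change the Bergman fan, regarded as a fan in its linear span.

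Assume now that $M$ is simple and connected, so that all cones are pointed. We record three consequences of Theorem \ref{coarse}. For the last two, note that $M_x$ is determined by its components and their ranks: its bases are the bases of $M$ that meet each component in the right number of elements.

\begin{enumerate}
\item[(R)] The ray generators are the $e_F$, where $F$ is a nonempty proper flat with $M|F$ and $M/F$ connected. They generate $N$. Indeed, if $M/i$ has components $C_1,\ldots,C_k$ with $k\geq2$, then $M$ is the parallel connection at $i$ of the connected matroids $M|(C_t\cup i)$ \cite[\S7.1]{Ox}. Each $e_{E\setminus C_t}$ is then a ray generator, and their sum is $e_i$.

\item[(C)] Distinct maximal cones have distinct spans (see also \cite[4.2]{KW}).

\item[(W)] If $x$ is interior to a wall $\tau$, then $M_x$ has one component $Y$ of rank two, with parallel classes $Y_1,\ldots,Y_m$, $m\geq3$. The rays of $\Sigma/\tau$ are generated by $e_{Y_1},\ldots,e_{Y_m}$. These vectors sum to zero in $N_\R/\spn\tau$ and satisfy no other relation. Distinct walls with the same span $W$ have distinct components $Y$, so their stars lie in distinct summands of $N_\R/W$.
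\end{enumerate}

For a pointed cone $\sigma$, let
$$\Lap_\sigma(a)=\int_\sigma e^{-a(x)}\,dx,$$
where the measure is normalized by the lattice in $\spn\sigma$. This is a nonzero rational function of the covector $a$. For a unimodular cone with generators $v_1,\ldots,v_p$ it equals $1/\big(a(v_1)\cdots a(v_p)\big)$.

\begin{lemma}\label{laplace}
Let $\sigma$ and $\sigma'$ be pointed rational cones with the same span. If $\Lap_\sigma$ and $\Lap_{\sigma'}$ are proportional, then the faces of $\sigma$ and the faces of $\sigma'$ span the same collection of subspaces.
\end{lemma}

\begin{proof}
Triangulate $\sigma$ without adding rays. This shows that $\Lap_\sigma$ has at most simple poles, along the hyperplanes $a(v)=0$ for $v$ a ray generator. The simplicial cones that contain $v$ project to a triangulation of the image $\sigma/v$ of $\sigma$ modulo $v$, so the residue along $a(v)=0$ is a nonzero multiple of $\Lap_{\sigma/v}$. Hence $\sigma$ and $\sigma'$ have the same ray generators up to sign, and the corresponding quotient cones again satisfy the hypothesis. Every nonzero face contains a ray, so the lemma follows by induction on dimension.
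\end{proof}

\section{The intersection pairing}\label{pairing}

Let $R=\C[s]/(s^{d+1})$. For $a\in N^\vee_\C=H^1(U;\C)$, let $R_a$ be the rank one local system of $R$-modules on $U$ whose monodromy along a loop of class $v\in N$ is $\exp(-2\pi\sqrt{-1}\,s\,a(v))$, and let $R_{-a}$ be its dual. Trivialize $R_a/sR_a$; any two trivializations differ by an automorphism of $R_a$. This identifies the subsheaves $s^dR_{\pm a}$ with the constant sheaf $\C$.

Any $\alpha,\beta\in\bigwedge^dN_\C^\vee$ define classes in $H^d(U;\C)$ by the cup product, and hence classes
$$s^d\alpha\in H^d(U;R_a)\qquad\text{and}\qquad s^d\beta\in H^d(U;R_{-a}).$$

\begin{definition}\label{Q}
Suppose that these are the images of compactly supported classes $\gamma\in H^d_c(U;R_a)$ and $\eta\in H^d_c(U;R_{-a})$. We define $Q_a(\alpha,\beta)\in\C$ by
$$\int_U\gamma\cup\eta=s^d\,Q_a(\alpha,\beta).$$
\end{definition}

The left side equals both $\int\gamma\cup s^d\beta$ and $\int s^d\alpha\cup\eta$, so it depends on neither of the two lifts. The first expression shows that it is a multiple of $s^d$, and that
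\begin{equation}\label{reduce}
Q_a(\alpha,\beta)=\int_U\gamma_0\cup\beta,
\end{equation}
where $\gamma_0\in H_c^d(U;\C)$ is the reduction of $\gamma$ modulo $s$.

A proper homotopy equivalence $f:U\to U'$ pulls back all of the objects in Definition \ref{Q}, and it has degree $\pm1$. If we use $f_*$ to identify $N$ with $N'$, it follows that
\begin{equation}\label{invariant}
Q_a=(\deg f)\,Q'_a
\end{equation}
whenever the right side is defined.

The following formula is the analogue for $Q_a$ of the formulas of \cite{Ma,La}. For a complete flag $I=(F_1\subset\cdots\subset F_d)$ of nonempty proper flats, put $e_I=e_{F_1}\wedge\cdots\wedge e_{F_d}$.

\begin{theorem}\label{formula}
If $a(e_F)\neq0$ for every nonempty proper flat $F$, then $Q_a$ is defined, and
$$Q_a(\alpha,\beta)=\kappa\sum_{I}\frac{\alpha(e_I)\,\beta(e_I)}{\prod_{F\in I}a(e_F)}.$$
Here $I$ runs over the complete flags, and $\kappa\neq0$ depends only on $d$.
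\end{theorem}

\begin{proof}
Let $j:U\to\overline U$ be the maximal wonderful compactification \cite{DP}. Its boundary $D$ is a simple normal crossings divisor with one component $D_F$ for each nonempty proper flat, and the meridian of $D_F$ has class $e_F$. The intersection $D_I=\bigcap_{F\in I}D_F$ is nonempty exactly when $I$ is a flag, and it is a single point when $I$ is complete.

Let $\Omega^\bullet=\Omega^\bullet_{\overline U}(\log D)$. Represent $a$ by the form $\omega_a=\sum a_i\,d\log z_i$, and represent $\alpha$ and $\beta$ by the corresponding logarithmic $d$-forms. (We absorb powers of $2\pi\sqrt{-1}$ into $\kappa$.) With the differential $\nabla=d+s\,\omega_a\wedge$, the complexes $\Omega^\bullet\otimes R$ and $\Omega^\bullet(-D)\otimes R$ represent ${\bf R}j_*R_a$ and $j_!R_a$. This is standard for constant coefficients \cite[\S2]{EV}, and our case follows by filtering by powers of $s$.

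Put $\Omega^\bullet_I=\Omega^\bullet\otimes\mathcal O_{D_I}$. The Mayer--Vietoris resolution of $\mathcal O(-D)$ shows that $j_!R_a$ is also represented by
$$\mathcal C^\bullet=\bigoplus_I\xi_I\,\Omega_I^\bullet\otimes R,\qquad\text{with differential}\quad\nabla+\sum_F\xi_F.$$
Here $I$ runs over all flags, the $\xi_F$ are anticommuting symbols of degree one, $\xi_I=\prod_{F\in I}\xi_F$, and multiplication by $\xi_F$ includes restriction to $D_F$. Projection to the summand $I=\emptyset$ induces the map from $H^*_c(U;R_a)$ to $H^*(U;R_a)$.

If $F\in I$ and $t$ is a local equation for $D_F$, then contraction with $t\partial_t$ defines an operator $\iota_F$ on $\Omega^\bullet_I$ that does not depend on the coordinates. The Lie derivative along $t\partial_t$ vanishes on $\Omega_I^\bullet$, and $\iota_F\omega_a=a(e_F)$. Cartan's formula therefore gives
$$\nabla\iota_F+\iota_F\nabla=s\,a(e_F).$$
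Working for a moment over $\C[s,s^{-1}]$, consider the commuting operators $\Theta_F=1+\xi_F\iota_F/(s\,a(e_F))$. The last identity says that $\nabla\Theta_F=\Theta_F(\nabla-\xi_F)$. Thus $\Theta=\prod_F\Theta_F$ satisfies
$$\Big(\nabla+\sum_F\xi_F\Big)\Theta=\Theta\nabla.$$
Since $\alpha$ is a holomorphic form of top degree, $\nabla\alpha=0$, and so $\gamma=s^d\Theta\alpha$ is closed. No more than $d$ boundary components meet, so $\gamma$ involves no negative powers of $s$ and defines a cocycle in $\mathcal C^\bullet$. Its summand for $I=\emptyset$ is $s^d\alpha$, so it is a lift as in Definition \ref{Q}. The same construction lifts $s^d\beta$.

Modulo $s$, only the complete flags contribute to $\gamma$. In coordinates $t_1,\ldots,t_d$ that cut out the boundary at the point $D_I$, the value of $\alpha$ at that point is $\alpha(e_I)\,d\log t_1\wedge\cdots\wedge d\log t_d$, and similarly for $\beta$. Up to a sign depending only on $d$, the class $\gamma_0\cup\beta$ is therefore represented by
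$$\sum_I\frac{\alpha(e_I)\,\beta(e_I)}{\prod_{F\in I}a(e_F)}\;\xi_I\,d\log t_1\wedge\cdots\wedge d\log t_d.$$
The cocycle $\xi_I\,d\log t_1\wedge\cdots\wedge d\log t_d$ is supported at the point $D_I$. Its integral can be computed in a polydisc, so it is the same for all $I$. When $d=1$, its class is the image of $[d\log t]$ under the connecting map from $H^1$ of a small circle to $H^2_c$ of the punctured disc, and the integral is $\pm2\pi\sqrt{-1}$. The general case is an external product of $d$ such classes, so the integral is nonzero. Now apply \eqref{reduce}.
\end{proof}

Suppose that $M$ is connected. For a maximal cone $\sigma$, let $[\sigma]$ be a generator of $\bigwedge^d(N\cap\spn\sigma)$. The cones of complete flags subdivide the maximal cones, so Theorem \ref{formula} can be written as
\begin{equation}\label{tensor}
Q_a=\kappa\sum_\sigma\Lap_\sigma(a)\;[\sigma]\otimes[\sigma].
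\end{equation}

\section{Sign changes}\label{signs}

Reversing one ray of a simplicial cone only changes the sign of its Laplace transform. In this section we show that there is very little freedom to make such changes in a Bergman fan. We start in dimension two, where we call two rays {\em adjacent} if they span a cone.

\begin{lemma}\label{surface}
Let $\Phi$ and $\Phi'$ be two-dimensional stars in Bergman fans, lying in the same lattice. Suppose that the rays of $\Phi$ are labeled by signs, with adjacent rays labeled oppositely, and that multiplying each ray by its sign turns $\Phi$ into $\Phi'$. Then $\Phi$ is a product of two one-dimensional fans.
\end{lemma}

\begin{proof}
By Theorem \ref{coarse}, a two-dimensional star is either such a product or the Bergman fan of a simple connected matroid $P$ of rank three. If some point of $P$ lies on only two lines, then $P$ is their parallel connection and the fan is again a product. Otherwise the ray generators are the $e_i$, together with the $e_X$ for long lines $X$. In this case $e_X$ is adjacent to $e_i$ when $i\in X$, and $e_i$ is adjacent to $e_k$ when $\{i,k\}$ is a line.

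In all cases, the ray generators adjacent to a ray generator $v$ sum to $-b(v)v$ for an integer $b(v)$. In a product, $b$ is zero. Otherwise
$$b(e_X)=-1\qquad\text{and}\qquad b(e_i)=1-\#\{\text{long lines through }i\}.$$
Passing from $\Phi$ to $\Phi'$ changes the sign of $b$.

The adjacency graph of $\Phi$, which is also that of $\Phi'$, has no triangles. So if either fan is not a product, then its matroid has at most one point that lies on no long line, since two such points would be adjacent to each other and to every other point. Suppose that $\Phi$ is not a product. As $P$ has no coloops, every line misses at least two points, and it follows that $P$ has at least two long lines. Then $\Phi'$ has two rays with $b=1$. These come from two points on no long line, which is a contradiction.
\end{proof}

\begin{proposition}\label{linear}
Let $\Sigma$ and $\Sigma'$ be the Bergman fans of simple connected matroids, with their lattices identified. Suppose that there is a bijection $\sigma\mapsto\sigma'$ of maximal cones such that the faces of $\sigma$ and of $\sigma'$ span the same collection of subspaces. Then there is a linear map $\pi$ that multiplies each ray generator of $\Sigma$ by $\pm1$ and carries $\Sigma$ onto $\Sigma'$.
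\end{proposition}

\begin{proof}
We first match the walls. Let $\tau$ be a wall of $\Sigma$ with span $W$, contained in the maximal cones $\sigma_1,\ldots,\sigma_m$. Each $\sigma'_k$ has a facet with span $W$, and the lines $\spn{\sigma'_k}/W=\spn{\sigma_k}/W$ form a minimal dependent set. By (W) for $\Sigma'$, these facets all coincide with one wall $\tau'$, and the $\sigma_k'$ are all of the maximal cones that contain it. The unique relation among the rays of $\Sigma/\tau$ has positive coefficients, and the same is true for $\Sigma'/\tau'$. Hence $\sigma_k$ and $\sigma_k'$ lie on the same side of $W$ for all $k$, or on opposite sides for all $k$. Put $\epsilon(\tau)=1$ or $-1$ accordingly.

If $v$ is a ray generator of a maximal cone $\sigma$, then exactly one of $\pm v$ is a ray generator of $\sigma'$. When $v$ lies in a facet $\tau$ of $\sigma$, this generator lies in $\tau'$. The star of $v$ is connected in codimension one, so the sign does not depend on $\sigma$; call it $\epsilon(v)$. By construction,
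\begin{equation}\label{omit}
\epsilon(v)=\epsilon(\tau)\quad\text{if $\tau$ is a facet of $\sigma$ and $v\in\sigma\setminus\tau$.}
\end{equation}

For any cone $\tau$, let $\tau_+$ and $\tau_-$ be spanned by its rays of each sign. By \eqref{omit}, each facet of a maximal cone $\sigma$ contains $\sigma_+$ or $\sigma_-$. A vector in $\spn{\sigma_+}\cap\spn{\sigma_-}$ thus lies in the span of every facet, and is zero. So $\sigma=\sigma_+\times\sigma_-$, and the rule $\pi(v)=\epsilon(v)v$ extends linearly over $\sigma$ and maps it onto $\sigma'$. We obtain a piecewise linear map $\pi:\Sigma\to\Sigma'$. Exchanging the two fans gives its inverse, so $\pi$ induces a bijection of cones that preserves inclusions and spans.

Next we show that $\pi$ is linear on the union of the maximal cones $\sigma_1,\ldots,\sigma_m$ around a wall $\tau$. Replacing $\Sigma'$ by $-\Sigma'$ if necessary, assume that $\epsilon(\tau)=1$, so that $(\sigma_k)_-=\tau_-$ for all $k$. Choose $u_k\in\spn{(\sigma_k)_+}$ lifting the ray generators of $\Sigma/\tau$. Their sum $w$ lies in $\spn\tau$, and they satisfy no other relation modulo $\spn\tau$. It is therefore enough to show that $w\in\spn{\tau_+}$, for then the linear map $\pi|_{\spn\tau}$ has an extension that fixes every $u_k$.

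Let $\rho$ be the product of $\tau_+$ with a facet of $\tau_-$. Each ray of $\Sigma/\rho$ comes from a wall $\tau_1\supset\rho$. Since $\tau_1=(\tau_1)_+\times(\tau_1)_-$, the rays of $\tau_1$ outside $\rho$ have a common sign, with which we label $\tau_1/\rho$. Multiplying by the labels turns $\Sigma/\rho$ into $\Sigma'/\pi(\rho)$. By \eqref{omit}, all of the neighbors of a given ray of $\Sigma/\rho$ have the same label. The ray $\tau/\rho$ is negative and its neighbors are positive, so by connectedness adjacent rays are always labeled oppositely. Lemma \ref{surface} now says that $\Sigma/\rho$ is a product. Modulo $\spn\rho$, the vector $w$ lies in the span of one factor, because it is a multiple of the generator of $\tau/\rho$. It also lies in the span of the other, because each $u_k$ lies on the line of a neighbor of $\tau/\rho$. Hence $w\in\spn\rho$. Intersecting over all facets of the pointed cone $\tau_-$, we get $w\in\spn{\tau_+}$.

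Finally, let $A\subset B$ be flats whose ranks differ by two. The sets $F\setminus A$, for $F$ a flat strictly between them, partition $B\setminus A$, so
$$e_B-e_A=\sum_F(e_F-e_A).$$
All of these vectors lie in the flag cones around a single flag cone of dimension $d-1$. We have shown that $\pi$ is linear there, so it respects this relation. By induction on rank, $\pi(e_B)=\sum_{i\in B}\pi(e_i)$ for every flat $B$, including $B=E$. Thus $\pi$ is the restriction of a linear map on $N_\R$.
\end{proof}

\section{Recovering the fan and the matroid}\label{recover}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $\A$ and $\A'$ be arrangements in $\C P^d$ with $M$ connected, and let $f:U\to U'$ be a proper homotopy equivalence, for example a homeomorphism. Then $M'$ is connected, and there is an involution $\pi$ of $N$, congruent to the identity modulo $2$, such that
$$f_*\circ\pi:N\to N'$$
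is an isomorphism from $\Sigma$ to $\Sigma'$. If $M/i$ is connected for all $i$, then $\pi=\pm1$.
\end{theorem}

\begin{proof}
The Euler characteristic of $U$ is, up to sign, Crapo's beta invariant of $M$, which is nonzero exactly when $M$ is connected \cite{Cr}. Hence $M'$ is connected. Identify $N$ with $N'$ by $f_*$. By \eqref{invariant} and \eqref{tensor}, we have an identity of rational functions
\begin{equation}\label{equal}
\sum_{\sigma\subseteq\Sigma}\Lap_\sigma\;[\sigma]\otimes[\sigma]=\pm\sum_{\sigma'\subseteq\Sigma'}\Lap_{\sigma'}\;[\sigma']\otimes[\sigma'].
\end{equation}

We separate the terms according to their spans, as in \cite{BV}. Let $V\subseteq N_\R$ be a subspace of dimension $d$. Choose a covector $a_0$ that vanishes on $V$, but on no vector of a flat of $M$ or $M'$ outside of $V$. Each $\Lap_\sigma$ is a sum of terms $1/\prod_{F\in I}a(e_F)$, in which the $e_F$ form a basis of $\spn\sigma$. Therefore, for generic $a$,
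$$\lim_{t\to0}t^d\Lap_\sigma(a_0+ta)=\begin{cases}\Lap_\sigma(a)&\text{if }\spn\sigma=V,\\0&\text{otherwise,}\end{cases}$$
and likewise for $\sigma'$. Take this limit in \eqref{equal}. By (C), at most one term survives on each side. We obtain a bijection $\sigma\mapsto\sigma'$ of maximal cones with $\spn\sigma=\spn{\sigma'}$ and $\Lap_\sigma=\pm\Lap_{\sigma'}$.

Lemma \ref{laplace} and Proposition \ref{linear} now provide a linear map $\pi$ with $\pi(\Sigma)=\Sigma'$. It multiplies each ray generator by a sign, and the ray generators generate $N$ by (R). So $\pi$ is an involution of $N$ and is the identity modulo $2$. If every $M/i$ is connected, then every $e_i$ is an eigenvector. The only relation among the $e_i$ involves all of them, so they have the same eigenvalue.
\end{proof}

\begin{remark}
The signs are needed. Complex conjugation acts on $N$ by $-1$. If $M$ is a parallel connection, then $U$ is a product, and we may conjugate one factor only.
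\end{remark}

The variety $U\subseteq T$ has tropicalization $\Sigma$, with all multiplicities equal to one. Conversely, a subvariety of the torus whose tropicalization is the Bergman fan of a matroid, with multiplicities one, is a linear space realizing that matroid \cite{KP}, \cite[11.13]{Ka}. An isomorphism $\psi:\Sigma\to\Sigma'$ defines a monomial isomorphism $T\to T'$. The image of $U$ is thus the complement of an arrangement with matroid $M'$, which we denote by $\psi\A$. Together with Theorem \ref{main}, this shows that homeomorphisms lose no more of the matroid than isomorphisms of varieties do.

\begin{corollary}\label{sharp}
Suppose that $M$ is connected. For a simple matroid $M'$, the following are equivalent:
\begin{enumerate}
\item $M'$ is the matroid of an arrangement whose complement is homeomorphic to $U$;
\item $\Sigma(M')$ is isomorphic to $\Sigma(M)$;
\item $M'$ is the matroid of an arrangement whose complement is isomorphic to $U$ as a variety.
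\end{enumerate}
\end{corollary}

It remains to pass from the fan to the matroid.

\begin{definition}
We call $M$ {\em strongly connected} if $M/F$ is connected for every proper flat $F$ of rank at most two, including $F=\emptyset$.
\end{definition}

Examples include the braid arrangements, generic arrangements of at least $d+2$ hyperplanes, and all vertically $4$-connected matroids of rank at least four.

Following \cite{SW,Li}, we call a basis $B$ a {\em Cremona basis} if every $z_m$ with $m\notin B$ has the form $pz_i+qz_k$ with $i,k\in B$. The monomial map
\begin{equation}\label{cremona}
z_i\mapsto 1/z_i\quad(i\in B),\qquad z_m\mapsto z_m/(z_iz_k)\quad(m\notin B)
\end{equation}
then carries $U$ to the complement of the {\em Cremona transform} $\A^B$, in which each $pz_i+qz_k$ is replaced by $qz_i+pz_k$. This map preserves $\Sigma$ \cite[8.3]{SW}, so $\A^B$ has the same matroid as $\A$. In rank three, the next proposition is due to Shaw and Werner \cite{SW}.

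\begin{proposition}\label{strong}
If $M$ is strongly connected, $M'$ is simple, and $\psi:\Sigma\to\Sigma'$ is an isomorphism, then up to a relabeling of $E'$ the map $\psi$ is the identity or has the form \eqref{cremona}.
\end{proposition}

\begin{proof}
Identify the two fans by $\psi$, and write $e'_G$ for the vector of $G\subseteq E'$. By (R), each $e_i$ is a ray generator, so $e_i=e'_{G_i}$ for a nonempty proper flat $G_i$ of $M'$. Let $B=\{i\mid |G_i|>1\}$. If $B$ is empty, then $\psi$ is a relabeling. Assume that it is not, so that $d\geq2$.

The star of $e_i$ is $\Sigma(M/i)$. By strong connectedness, each parallel class of $M/i$ gives a ray of this star. These rays span the star linearly and form a minimal dependent set, so the star is not a product of two fans of positive dimension. But it is also $\Sigma(M'|G_i)\times\Sigma(M'/G_i)$. Hence $G_i$ has corank one for all $i\in B$.

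Let $i,k\in B$ be distinct, and let $X$ be the line that they span. We claim that
\begin{equation}\label{claim}
\text{if }j\notin G_i\cup G_k,\text{ then }\{j\}=G_m\text{ for some }m\in X\setminus B.
\end{equation}
If $X=\{i,k\}$, then $e_i+e_k\in\Sigma$, so $G_i\cup G_k$ is a flat. It properly contains $G_i$, so it is all of $E'$.

Suppose that $X$ is long. A complete flag through $X$, with its rank one flat omitted, lies in a wall whose star has ray generators $e_m$, $m\in X$. Apply (W) for $M'$ to this wall. We get disjoint nonempty sets $Y_m\subseteq E'$, with union $Y$, such that the indicator function of $G_m$ differs on $Y$ by a constant from a positive multiple of that of $Y_m$. Thus $G_m\cap Y=Y_m$.

The function $c(j)=\#\{m\in X\mid j\in G_m\}$ represents the ray generator $e_X$. It therefore takes two consecutive values, the larger one on a nonempty proper flat $G$. It takes the value $1$ on $Y$. If the values were $0$ and $1$, then $G$ would properly contain $G_i$, which is impossible. So the values are $1$ and $2$. For $l\in B\cap X$ we have $e_l+e_X\in\Sigma$, so $G_l\cup G$ is a flat. It misses $Y_m$ for $m\neq l$, hence it equals $G_l$, and $G\subseteq G_l$. As $c=2$ on $G$, we get $B\cap X=\{i,k\}$. Since $c\geq1$ everywhere, \eqref{claim} follows.

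Because $\sum e_i=0$, the sets $S_j=\{i\in E\mid j\in G_i\}$ all have the same size $\delta$. They are distinct, because the $e_i$ span $N$. Call $j\in E'$ {\em old} if $\{j\}=G_m$ for some $m\notin B$, and {\em new} otherwise. There are $|B|$ new elements. Among the flats $G_i$ with $i\in B$, a new element is missed by $|B|-\delta$, and an old one by $|B|-\delta+1$. By \eqref{claim}, $|B|-\delta\leq1$. If $|B|=\delta$, then every new $j$ has $S_j=B$, so $|B|=\delta=1$. The one flat $G_i$ with $i\in B$ then contains no old elements and is a singleton, a contradiction.

Thus $|B|-\delta=1$, and the new elements can be labeled $j(i)$, $i\in B$, with $S_{j(i)}=B\setminus\{i\}$. They are independent in $M'$, since $G_i$ contains all of them except $j(i)$. So $|B|\leq d+1$. The old element $j$ with $\{j\}=G_m$ has $S_j=\{m\}\cup B\setminus\{i,k\}$ for some $i,k\in B$, and $m$ lies on the line through $i$ and $k$ by \eqref{claim}. Hence $B$ spans $M$ and is a Cremona basis. The map $\psi$ is given by $z'_j=\prod_{i\in S_j}z_i$, and dividing by $\prod_{i\in B}z_i$ gives \eqref{cremona}.
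\end{proof}

\begin{corollary}\label{matroid}
If $M$ is strongly connected and $U$ is properly homotopy equivalent to $U'$, then $M$ is isomorphic to $M'$.
\end{corollary}

\section{Real arrangements}\label{real}

Suppose that the $z_i$ are real. The components of the real locus of $T=N\otimes\C^*$ are indexed by $N/2N$, and distinct chambers of $\A$ lie in distinct components. Let
$$\Top(\A)\subseteq N/2N$$
be the set of components that contain a chamber. This is the set of topes of the oriented matroid, modulo a global sign, and so it determines the oriented matroid \cite[\S4.2]{BLSWZ}. Changing the signs of the forms $z_i$ translates it. The pair $(\Sigma,\Top)$ is closely related to the real phase structures of \cite{RRS}.

\begin{theorem}\label{eq}
Let $\A$ and $\A'$ be real arrangements in $\C P^d$, with $M$ connected. The following are equivalent:
\begin{enumerate}
\item there is a $\Z_2$-equivariant homeomorphism $U\to U'$;
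\item there is a $\Z_2$-equivariant map $U\to U'$ that is a proper homotopy equivalence;
\item there is an isomorphism $\psi:\Sigma\to\Sigma'$ that takes $\Top(\A)$ to a translate of $\Top(\A')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). Let $f$ be a map as in (2). Join two real points $p,q\in U$ by a path, and close it up with the conjugate path. The function $z_i/z_k$ winds an odd number of times along this loop exactly when it has opposite signs at $p$ and $q$. The class of the loop in $N/2N$ is therefore the difference of the sign vectors of $p$ and $q$. Since $f$ is equivariant, it follows that $f_*$ maps $\Top(\A)$ into a translate of $\Top(\A')$. The two sets have the same size, because the number of chambers is the total Betti number of the complement \cite{OT,Pr}. The isomorphism $\psi=f_*\pi$ of Theorem \ref{main} agrees with $f_*$ modulo $2$, which proves (3).

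Now assume (3). The monomial map defined by $\psi$ commutes with conjugation, so $\psi\A$ is a real arrangement, its complement is equivariantly isomorphic to $U$, and $\Top(\psi\A)=\psi\Top(\A)$. After changing the signs of some forms, we may thus assume that $\A$ and $\A'$ have the same oriented matroid.

We finish with an equivariant version of an argument of Bj\"orner and Ziegler \cite{BZ}. Fix an element $0\in E$. In each nonzero face $F$ of the central arrangement in $\R^{d+1}$ defined by $\A$, choose a point $p_F$, in such a way that $p_{-F}=-p_F$ and $z_0(p_F)\in\{0,\pm1\}$. Do the same for $\A'$. Send $p_F$ to $p'_F$, and extend linearly over the simplicial cones spanned by chains of faces. This gives an odd homeomorphism $h$ of $\R^{d+1}$ that preserves the value of $z_0$ and the sign of every $z_i$. Regard $U$ and $U'$ as subsets of the affine spaces $z_0=1$ and $z'_0=1$. Then
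$$x+\sqrt{-1}\,y\;\longmapsto\;h(x)+\sqrt{-1}\,h(y)$$
is an equivariant homeomorphism from $U$ to $U'$.
\end{proof}

We call two oriented matroids isomorphic if they agree after relabeling and reorientation. Proposition \ref{strong} turns Theorem \ref{eq} into the following statement.

\begin{corollary}\label{oriented}
Let $\A$ and $\A'$ be real, with $M$ strongly connected. Their complements are equivariantly homeomorphic if and only if the oriented matroid of $\A'$ is isomorphic to that of $\A$ or to that of a Cremona transform $\A^B$.
\end{corollary}

\section{Disconnected matroids}\label{disc}

When $M$ is disconnected, $U$ has a factor of $\C^*=\R\times S^1$. The factor $\R$ puts us in the stable range for thickenings \cite{Wa}, and the factor $S^1$ kills Whitehead torsion. As a result, the smooth structure carries no information beyond the homotopy type.

\begin{theorem}\label{flex}
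Let $\A$ and $\A'$ be arrangements in $\C P^d$, with $M$ disconnected. If $U$ and $U'$ are homotopy equivalent, then they are diffeomorphic.
\end{theorem}

\begin{proof}
If $M$ has $k+1$ components, then $U\cong V\times(\C^*)^k$, where $V$ is the product of the projective complements of the components. We have $k\geq1$ and $\chi(V)\neq0$. Write $U'\cong V'\times(\C^*)^{k'}$ in the same way.

The Gottlieb subgroup of the fundamental group is a homotopy invariant and is compatible with products. It is the whole group for a torus, and it is trivial for a finite complex of nonzero Euler characteristic \cite{Go}. A homotopy equivalence $U\to U'$ therefore takes $\Z^k$ onto $\Z^{k'}$. So $k=k'$, and the composite $V\to U\to U'\to V'$ is an isomorphism on all homotopy groups. Let $p$ be the complex dimension of $V$ and $V'$. It suffices to prove that $V\times\C^*$ is diffeomorphic to $V'\times\C^*$, and this is clear for $p\leq1$.

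Let $p\geq2$. Since $V$ is an affine open subvariety of $\C^p$, the product $V\times\R$ is the interior of a compact parallelizable manifold $Z$ of dimension $2p+1$, built from handles of index at most $p$. Define $Z'$ similarly. By the Smale--Hirsch theorem, the homotopy equivalence is homotopic to an immersion of $Z$ in the interior of $Z'$. By general position we may take it to be injective on the $p$-dimensional spine of $Z$, and after shrinking $Z$ toward the spine it is an embedding.

The spines of $Z$ and $Z'$ have codimension at least three. Hence $Z'\setminus\operatorname{int}Z$ and both of its boundary components have the same fundamental group as $Z'$, and excision and duality show that it is an $h$-cobordism. Its product with $S^1$ has zero torsion and dimension $2p+2\geq6$, so it is trivial by the $s$-cobordism theorem. Thus $Z\times S^1$ is diffeomorphic to $Z'\times S^1$, and we pass to interiors.
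\end{proof}

The complement of an essential central arrangement in $\C^d$ is covered by Theorem \ref{flex}, since the hyperplane at infinity is a coloop.

\section{Examples}\label{examples}

The first two examples below show that the hypotheses of Section \ref{recover} are needed, and the third illustrates the real classification.

\begin{example}\label{falk}
Consider two arrangements of six lines, each with two triple points and otherwise only double points. In $\A$ the triple points are $\{1,2,3\}$ and $\{4,5,6\}$, and in $\A'$ they are $\{1,2,3\}$ and $\{3,4,5\}$. Falk \cite[3.1]{Fa} showed that $U$ and $U'$ are homotopy equivalent. The fan $\Sigma$ contains the opposite rays $e_{123}$ and $e_{456}$, while $\Sigma'$ has no opposite rays. So the word ``proper'' cannot be removed from Theorem \ref{main}.

By Theorem \ref{flex}, the complements $U\times\C^*$ and $U'\times\C^*$ of the corresponding central arrangements in $\C^3$ are diffeomorphic. Theorem \ref{jy} is therefore false for central complements.
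\end{example}

\begin{example}\label{twist}
Let
$$P=xyzw\,(x+w)(x+2y+3w)(x-z)(y-z),$$
and define two arrangements of nine planes in $\C P^3$ by the polynomials $P\cdot(y-2z)$ and $P\cdot(2x-z)$. The substitution $z\mapsto xy/z$ is an equivariant isomorphism between their complements, in both the projective and the central setting.

Each matroid has three long lines, of sizes $3$, $3$ and $4$. The four-point line meets one of the other two in the first matroid, and both of them in the second, so the matroids are not isomorphic. They are connected and remain so after contracting any point, but not after contracting the line spanned by $x$ and $y$. Thus lines cannot be left out of the definition of strong connectedness.
\end{example}

\begin{example}
Let $d\geq2$ and $n\geq d+2$. All generic arrangements of $n$ hyperplanes in $\C P^d$ have diffeomorphic complements \cite{Ra}. Their matroid is strongly connected and has no Cremona basis. By Corollary \ref{oriented}, the real ones fall into exactly one equivariant homeomorphism type for each isomorphism class of realizable uniform oriented matroids of rank $d+1$ on $n$ elements.

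In general the Cremona transforms in Corollary \ref{oriented} cannot be omitted. Liu \cite{Li} has shown that the arrangement
$$xyz(x+y)(x+2y)(x+z)(y-2z)(2y-z)=0$$
and its transform with respect to the basis $\{x,y,z\}$ have nonisomorphic oriented matroids.
\end{example}

Theorem \ref{main} depends on the behavior of $U$ at infinity, which the homotopy type does not see in Example \ref{falk}. The complements in that example are not aspherical, and this suggests a question.

\begin{question}
If $U$ and $U'$ are aspherical with isomorphic fundamental groups, and $M$ is connected, must $\Sigma$ be isomorphic to $\Sigma'$?
\end{question}

\end{document}
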